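\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem*{prop}{Proposition}
\newcommand{\rz}{{\mathbb R}}
\newcommand{\gz}{{\mathbb Z}}
\newcommand{\ez}{{\mathbb E}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cV}{{\mathcal V}}
\newcommand{\fS}{{\mathfrak S}}
\newcommand{\ve}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\La}{\Lambda}
\newcommand{\si}{\sigma}
\newcommand{\Si}{\Sigma}

\title{\bf A Central Limit Theorem for the Spectral Staircase\\
of Three Dimensional Tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
It is proved that the fluctuations of the spectral staircase of every rational flat torus in three dimensions have a Gaussian limit distribution. Neither a smoothing nor an ensemble average is involved. For the cubic torus this determines the limit distribution of the error term in the sphere problem. The result contradicts the conjecture that, on the global scale, classically integrable systems are distinguished by non-Gaussian fluctuations. The proof uses the trace formula, a resummation of the long periodic orbits, and a sharp, $\ve$-free form of the Robert--Sargos bound for $|x_1^\nu+x_2^\nu-x_3^\nu-x_4^\nu|$, which is established first. Thereafter the joint distribution of the fluctuations at two points of the spectrum is obtained, on average over their distance, in both the universality and the saturation regime.
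\end{abstract}

\section*{Introduction}

A bound quantum system has a discrete spectrum whether its classical limit is regular or chaotic. One therefore tries to recognize the type of the dynamics in the statistics of the levels. On the largest scale the relevant quantity is the deviation $N_{fl}=N-\overline N$ of the spectral staircase from its mean. Bolte's lectures \cite[section 3.4]{Bolte} lead up to the following general form of a conjecture of Aurich, Bolte and Steiner \cite{ABS}. After division by its root mean square, $N_{fl}$ should have a standard Gaussian limit distribution if the classical system is chaotic with only isolated and unstable periodic orbits. If the classical system is integrable the limit should be non-Gaussian, probably with a faster than Gaussian decay.

The second assertion is supported by theorems in two dimensions, beginning with those on the square torus \cite{HB,BCDL}; see \cite{Lam} for recent refinements. Higher dimensional tori with a Diophantine flux are studied in \cite{BB,KS}. In these examples the short periodic orbits carry nearly all of the variance. Gaussian laws have been proved for other quantities, namely for lattice points in slowly shrinking annuli \cite{HR,Wig} and for smoothed counting functions on hyperbolic surfaces \cite{Rud,RW}. For an unsmoothed staircase the closest precedent known to us is Beck's central limit theorem for quadratic irrational rotations and lattice points in right triangles \cite{Beck}. The latter is the counting problem of a two dimensional harmonic oscillator. We know of no compact Riemannian manifold for which a Gaussian law for $N_{fl}$ has been established.

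For the cubic torus in three dimensions $N_{fl}$ is the error term of the sphere problem. Jarn\'{\i}k \cite{Jar} found that its mean square contains an extra logarithm. This was taken up by Bleher and Dyson \cite{BD} and sharpened in \cite{Lau,HKLW}; for the latest pointwise bound see \cite{BK}. The limit distribution appears to have remained open. The expectation that it is Gaussian is not ours; to the best of our knowledge it goes back to Bleher and Dyson. We shall prove that, for $R$ uniformly distributed in $[T,2T]$ and $T\to\infty$,
\[
\frac{\#\{k\in\gz^3;\ |k|\le R\}-\frac{4\pi}{3}R^3}{R\sqrt{\log R}}
\]
converges in distribution to a centred Gaussian of variance $16\pi^2/(21\,\zeta(3))$. The analogous statement holds for all rational tori and rational rectangular boxes in three dimensions (Theorem \ref{T2} and section \ref{summary}). As in the analysis of chaotic systems in \cite{Bolte}, every dyadic range of orbit lengths up to $R$ contributes equally to the variance. The method of moments used in \cite{HR,Wig} reaches lengths $R^{o(1)}$, and these carry only a vanishing fraction of it.

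In the first part we represent $N_{fl}$ by a periodic orbit sum and transform the contribution of the long orbits. The second part contains the main new ingredient, a sharp count of near coincidences among four frequencies (Theorem \ref{T1}). In the third part we show that this four-point information suffices for a central limit theorem, and draw the consequences for the global eigenvalue statistics. Throughout, $e(t)=e^{2\pi it}$, $f\ll g$ means $f=O(g)$, and $f\asymp g$ means $f\ll g\ll f$.

\section{The Trace Formula for Rational Tori}

We use units with $\hbar=1=2m$. Let $\cL\subset\rz^3$ be a lattice of covolume $V$ with dual lattice $\cL^*$. The eigenvalues of $-\Delta$ on $\rz^3/\cL$ are $4\pi^2|k|^2$, $k\in\cL^*$. In terms of $R=\sqrt E/2\pi$ we thus have
\begin{equation}
N=\#\{k\in\cL^*;\ |k|\le R\}\ ,\qquad \overline N=\tfrac{4\pi}{3}VR^3\ ,\qquad N_{fl}=N-\overline N\ .
\end{equation}
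The geodesic flow is integrable. Its families of periodic orbits are labelled by the non-zero $l\in\cL$ and have lengths $|l|$. We call the torus {\it rational} if, after a rescaling, $|l|^2\in\gz$ for all $l\in\cL$, and we assume this normalization. In sections 1 and 3 implied constants may depend on $\cL$. With a large parameter $T$ we write
\[
\langle f\rangle:=\frac1T\int_\rz f(R)\,dR\ ,\qquad
\|f\|_j:=\Big(\frac1T\int_{T/2}^{3T}|f(R)|^j\,dR\Big)^{1/j}\ .
\]

\subsection{Multiplicities of Lengths}

Let $r(n)$ be the number of $l\in\cL$ with $|l|^2=n$, and put $b(n):=r(n)/\sqrt n$. For $(a,q)=1$ and $k\in\cL^*$ introduce the Gauss sums
\[
G(a,q;k):=\sum_{l\in\cL/q\cL}e\Big(\frac{a|l|^2+k\cdot l}{q}\Big)\ .
\]
Squaring shows that $|G|^2$ is at most $q^3$ times the number of $h\in\cL/q\cL$ with $2h\cdot l\equiv0$ mod $q$ for all $l$. Hence $G\ll q^{3/2}$, and the constants
\begin{equation}\label{SB}
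\fS:=\sum_{q=1}^\infty\ \sideset{}{^*}\sum_{a\bmod q}\frac{|G(a,q;0)|^2}{q^6}\ ,\qquad B:=\frac{4\pi^2}{V^2}\,\fS
\end{equation}
are finite and positive; the star indicates $(a,q)=1$. For $\cL=\gz^3$ the quantity $|G(a,q;0)|^2$ equals $q^3$, $0$ or $8q^3$ according as $q$ is odd, $q\equiv2$ mod $4$, or $4\,|\,q$. This gives $\fS=\frac{8\zeta(2)}{7\zeta(3)}=\frac{4\pi^2}{21\zeta(3)}$.

The truncated singular series
\[
c_P(n):=\frac{2\pi}{V}\sum_{q\le P}\ \sideset{}{^*}\sum_{a\bmod q}\frac{G(a,q;0)}{q^3}\,e\Big(-\frac{an}{q}\Big)
\]
is real and periodic, and its mean square $B_P$ tends to $B$ as $P\to\infty$. The following is a classical application of the circle method. An approximation of the same type for the modular surface is due to Peter \cite{Peter} and is used in \cite{Rud}.

\begin{lemma}\label{L1}
One has $\limsup_{X\to\infty}X^{-1}\sum_{n\le X}|b(n)-c_P(n)|^2\ll1/P$. Consequently $\sum_{n\le X}b(n)^2\sim BX$.
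\end{lemma}

\begin{proof}
Consider $\theta(z)=\sum_l e(|l|^2z)$ and $\theta_P(z)=\sum_{n\ge1}c_P(n)\sqrt n\,e(nz)$ on the line ${\rm Im}\,z=1/X$. Dissect ${\rm Re}\,z$ mod $1$ into Farey arcs of order $[\sqrt X]$. The arc around $a/q$ extends on either side to a distance between $1/(2q\sqrt X)$ and $1/(q\sqrt X)$. On it write $z=a/q+w$. Poisson summation yields
\[
\theta(z)=\frac{(-2iw)^{-3/2}}{Vq^3}\sum_{k\in\cL^*}G(a,q;k)\,e\Big(-\frac{|k|^2}{4q^2w}\Big)\ .
\]
Here $s:={\rm Im}\,(-1/q^2w)=1/(Xq^2|w|^2)\ge\frac12$. The terms $k\ne0$ therefore contribute $\ll X^{3/4}s^{3/4}e^{-cs}\ll X^{3/4}$, with some $c>0$.

By Lipschitz' formula, $2\pi\sum_{n\geq1}\sqrt n\,e(nw)=\sum_{j\in\gz}(-2i(w+j))^{-3/2}$. Thus the summand of $\theta_P$ belonging to $a/q$ agrees with the term $k=0$ up to $O(1)$ on its own arc, and is $O(X^{3/4})$ elsewhere. On the arcs with $q>P$ the terms $k=0$ have total square integral $\ll\sum_{q>P}q^{-2}X^2$. Parseval's identity now gives
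\[
\sum_{n\geq1} n\,|b(n)-c_P(n)|^2e^{-4\pi n/X}\ll X^2/P+O_P(X^{3/2})\ .
\]
The first claim follows on restricting to $X/2<n\le X$ and summing dyadically. The second follows from the triangle inequality as $P\to\infty$.
\end{proof}

\subsection{A Periodic Orbit Sum for the Spectral Staircase}

The mean value theorem of Montgomery and Vaughan \cite{MV} states that $\int_J|\sum a_ie(\omega_iR)|^2dR=\sum|a_i|^2(|J|+O(\delta_i^{-1}))$ for any interval $J$, where $\delta_i$ is the distance from the real number $\omega_i$ to the other frequencies. For real $a_n$ it implies
\begin{equation}\label{MV}
\int_J\Big|\sum_{n\geq1}a_n\cos(2\pi R\sqrt n)\Big|^2dR=\frac12\sum_{n\geq1}a_n^2\,\big(|J|+O(\sqrt n)\big)\ ,
\end{equation}
and likewise for sines. For $0\le s\le t\le1$ we define
\begin{equation}
F_{s,t}(R):=\sum_{T^s<\sqrt n\le T^t}\frac{b(n)}{\sqrt n}\cos(2\pi R\sqrt n)\ ,\qquad \si^2:=B\log T\ .
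\end{equation}

\begin{lemma}\label{L2}
One has $\big\|\frac{\pi}{VR}N_{fl}+F_{0,1}\big\|_2\ll1$.
\end{lemma}

\begin{proof}
Let $\varphi$ be a smooth radial probability density supported in the unit ball. Convolve the indicator function of $\{|k|\le R\}$ with $T^3\varphi(T\,\cdot)$. This changes $N$ by at most the number of $k\in\cL^*$ with $||k|-R|\le1/T$.

Choose an integer $d\geq1$ with $d|k|^2\in\gz$ on $\cL^*$, and let $r^*(m)$ count the solutions of $d|k|^2=m$. The change is bounded by the sum of the $O(1)$ numbers $r^*(m)$ with $m-dR^2\ll1$. Each $m$ occurs for a set of $R$ of length $O(1/T)$. By Lemma \ref{L1} for $\sqrt d\,\cL^*$, the mean square of the change is $\ll T^{-2}\sum_{m\ll T^2}r^*(m)^2\ll T^2$, which is admissible.

By Poisson summation the smoothed staircase equals
\[
\overline N+V\sum_{n\ge1}r(n)\,\hat\varphi\Big(\frac{\sqrt n}{T}\Big)
\Big[-\frac{R\cos(2\pi R\sqrt n)}{\pi n}+\frac{\sin(2\pi R\sqrt n)}{2\pi^2n^{3/2}}\Big]\ .
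\]
The sine terms are $O(\log T)$. Finally, $\hat\varphi(u)=1+O(u)$ and $\hat\varphi$ decreases rapidly. Hence (\ref{MV}) and Lemma \ref{L1} show that passing to the sharp cut-off in $F_{0,1}$ costs $O(1)$ in norm.
\end{proof}

We normalize the fluctuations by
\begin{equation}\label{Wdef}
W:=\frac{N_{fl}}{\sqrt{\cV}}\ ,\qquad \cV:=4\,\fS\,R^2\log R\ ,
\end{equation}
with $W:=0$ for $R\le2$. Lemmas \ref{L1} and \ref{L2} together with (\ref{MV}) give
\begin{equation}\label{WF}
\|W+F_{0,1}/\si\|_2\to0\qquad\mbox{and}\qquad\frac1{|J|}\int_JW^2\,dR\to1
\end{equation}
for intervals $J\subset[T/2,3T]$ of length $\gg T$. The second relation is the mean square law of \cite{Jar,BD}.

\subsection{Resummation of the Long Orbits}

Fix $P$, let $p$ be a period of $c_P$, and put $\hat c(q):=p^{-1}\sum_{n\bmod p}c_P(n)e(qn/p)$. Then $\sum_{q\bmod p}|\hat c(q)|^2=B_P$. Fix also a smooth $\psi\ge0$ supported in $[\frac12,2]$ with $\sum_{m\in\gz}\psi(v/2^m)=1$ for $v>0$. When $\ell$ is a power of two, the orbits of length about $\ell$ are represented by the real part of
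\begin{equation}\label{hdef}
h_\ell(R):=\sum_{n\geq1}\frac{c_P(n)}{\sqrt n}\,\psi\Big(\frac{\sqrt n}{\ell}\Big)\,e(R\sqrt n)\ .
\end{equation}
This sum has about $\ell^2$ terms. For $\ell>T^{1/3}$ van der Corput's transformation replaces it by a shorter one.

\begin{lemma}\label{L3}
Let $T^{1/3}\le\ell\le T$, $H=T/\ell$ and $T/4\le R\le4T$. Then
\[
h_\ell(R)=e(-\tfrac18)\sum_{q\ge1}\hat c(q)\sqrt{\frac{2p}{q}}\ \psi\Big(\frac{pR}{2q\ell}\Big)\,e\Big(\frac{pR^2}{4q}\Big)+O_P\big(H^{-1/2}\ell^{-2}\big)\ .
\]
\end{lemma}

\begin{proof}
Poisson summation in residue classes mod $p$ and the substitution $n=v^2$ give
\[
h_\ell(R)=2\sum_{q\in\gz}\hat c(q)\int\psi(v/\ell)\,e(Rv-qv^2/p)\,dv\ .
\]
If $q\notin[pH/100,100pH]$, the derivative of the phase is $\gg T+|q|\ell$ in modulus. Repeated integration by parts bounds the integral by $O(\ell\,(T\ell+|q|\ell^2)^{-10})$, so these terms are negligible. For the remaining $O(H)$ values of $q$ we complete the square. Stationary phase for a quadratic phase evaluates the integral as
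\[
e\Big(\frac{pR^2}{4q}-\frac18\Big)\sqrt{\frac{p}{2q}}\ \Big[\psi\Big(\frac{pR}{2q\ell}\Big)+O\Big(\frac1{q\ell^2}\Big)\Big]\ ,
\]
uniformly in the position of the stationary point. Summing the errors proves the claim.
\end{proof}

\section{Correlations among Four Frequencies}

The sum (\ref{hdef}) has frequencies $n^{1/2}$, whereas the one in Lemma \ref{L3} has frequencies $q^{-1}$ in the variable $pR^2/4$. Their fourth moments thus lead to the cases $\nu=\frac12$ and $\nu=-1$ of one counting problem. This section is independent of the previous one and has its own notation.

\subsection{Mean Values and a Diophantine Inequality}

Let $\Phi(x):=x_1^\nu+x_2^\nu-x_3^\nu-x_4^\nu$, and for $A\ge2$, $H\geq1$ put
\[
\cS_A(H):=\big\{x\in\gz^4\cap[H/A,AH]^4;\ |\Phi(x)|\le AH^{\nu-2}\big\}\ .
\]
We call $x$ {\it diagonal} if $\{x_1,x_2\}=\{x_3,x_4\}$. There are $\asymp H^2$ diagonal solutions.

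\begin{theorem}\label{T1}
Let $\nu\in\rz\setminus\{0,1,2\}$. With constants depending only on $\nu$ and $A$, one has for $H\ge1$ and $0<\kappa\le1$
\[
\#\cS_A(H)\ll H^2\ ,\qquad
\#\{x\in\cS_A(H);\ 0<|x_1-x_3|\le\kappa H\}\ll\kappa^{1/18}H^2\ .
\]
\end{theorem}

Robert and Sargos \cite{RS} proved the first bound with $H^{2+\ve}$, and Huang \cite{Huang} improved this to $H^2\exp(c\sqrt{\log H})$. Since our periodic orbit sum contains only $\log T$ dyadic scales, neither result suffices here. The exponent $\nu=2$ has to be excluded, because $x_1^2+x_2^2=x_3^2+x_4^2$ has $\gg H^2\log H$ solutions.

The proof attaches a lattice to each point of the surface $\Phi=0$, as in Elkies' method \cite{Elkies}. Like \cite{RS,Huang} it uses projective duality and an induction on scales. The separate treatment of rational planes is modelled on the work of Eskin, Margulis and Mozes on quadratic forms of signature $(2,2)$ \cite{EMM}. For a related use of lattice dynamics near hypersurfaces see \cite{Smith}. The gain that closes our induction comes from the fact that, in the positive orthant, the surface contains no lines other than the diagonal ones.

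We need a standard link between counting and mean values, compare \cite{RS}. For a finite family of real numbers $\omega_i$ let $\cP(\delta)$ be the number of ordered pairs $(i,j)$ with $|\omega_i-\omega_j|\le\delta$.

\begin{lemma}\label{L4}
One has $\cP(C\delta)\ll C\,\cP(\delta)$ for $C\ge1$. If $J$ is an interval of length $X$ and $|a_i(t)|+X|a_i'(t)|\le1$ on $J$, then
\[
\frac1X\int_J\Big|\sum_ia_i(t)e(\omega_it)\Big|^2dt\ \ll\ \cP(1/X)\ \ll\ \frac1X\int_{-X}^X\Big|\sum_ie(\omega_it)\Big|^2dt\ .
\]
\end{lemma}

\begin{proof}
If $n_j$ frequencies lie in $[j\delta,(j+1)\delta)$, then $\cP(\delta)\asymp\sum n_j^2$, which gives the first claim. For constant $a_i$, majorize the indicator function of $J$ by a Fej\'er kernel with Fourier transform supported in $[-1/X,1/X]$. For variable $a_i$, write $a_i(t)=a_i(t_0)+\int_{t_0}^ta_i'$ and use Minkowski's inequality. For the last bound insert the weight $1-|t|/X$. Its Fourier transform is non-negative, and is $\gg X$ on $[-1/2X,1/2X]$.
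\end{proof}

The dual exponent $\nu^*=\nu/(\nu-1)$ is again different from $0,1,2$, and $\nu^{**}=\nu$. Let $K=K(H)$ be the supremum of $h^{-2}\#\cS_2(h)$ over $1\le h\le H$ and over both exponents $\nu,\nu^*$. Trivially $1\le K(H)\ll H^2$. For any $A'$ and for both exponents we have
\begin{equation}\label{enlarge}
\#\cS_{A'}(h)\ll_{A'}Kh^2\ ,\qquad1\le h\le H/A'\ .
\end{equation}
To see this, apply Lemma \ref{L4} to the frequencies $x_1^\nu+x_2^\nu$ with $X=h^{2-\nu}$. The left side is then bounded by the fourth moment of $\sum_{h/A'\le n\le A'h}e(n^\nu t)$. Split this sum into $O(1)$ dyadic pieces and apply Lemma \ref{L4} to each of them in the opposite direction.

\subsection{Short Lattice Vectors}

From now on $A$ is fixed, $H$ is large and $\cS=\cS_A(H)$. Constants depend only on $\nu$ and $A$. We write $\hat x=x/|x|$. All unit vectors at which $\Phi$ is evaluated will lie in a fixed compact subset of $(0,\infty)^4$.

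Let $\Si:=\{\xi\in(0,\infty)^4;\ |\xi|=1,\ \Phi(\xi)=0\}$ and $n_\xi:=\nabla\Phi(\xi)/|\nabla\Phi(\xi)|$. By Euler's relation $n_\xi\perp\xi$ on $\Si$. Hence $\Si$ is a smooth surface with tangent plane $T_\xi=\{\xi,n_\xi\}^\perp$, and a unit vector $\eta$ lies within $O(|\Phi(\eta)|)$ of $\Si$. The Hessian $Q_\xi$ of $\Phi$ has signature $(2,2)$ and satisfies $Q_\xi(\xi,\cdot)=(\nu-1)\nabla\Phi(\xi)$. Thus $\xi$ is a null vector whose $Q_\xi$-orthogonal complement is $\rz\xi\oplus T_\xi$. It follows that $Q_\xi$ has signature $(1,1)$ on $T_\xi$.

For $\xi\in\Si$ define a euclidean norm on $\rz^4$ by
\begin{equation}
|v|_\xi^2:=H^{-2}(v\cdot\xi)^2+|v_T|^2+H^2(v\cdot n_\xi)^2\ ,
\end{equation}
where $v_T$ is the projection of $v$ to $T_\xi$. Notice that $|v|\le H|v|_\xi$. Taylor's formula gives
\begin{equation}\label{taylor}
\Phi(\eta)=|\nabla\Phi(\xi)|\ \eta\cdot n_\xi+O(|\eta-\xi|^2)\ .
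\end{equation}
Suppose that $\eta\perp b$ are unit vectors with $|\eta-\xi|\ll\La/H$ and $\Phi(\eta)\ll\La^2/H^2$, where $\La\ge1$. Then
\begin{equation}\label{norms}
|\eta|_\xi\ll\La^2/H\ ,\qquad|b|_\xi\ll\La+H|\nabla\Phi(\eta)\cdot b|\ .
\end{equation}
For $\La=1$ the second bound can be reversed, since $|b|_\xi^2\ge1-(b\cdot\xi)^2$ and $|b|_\xi\ge H|b\cdot n_\xi|$.

In the norm $|\cdot|_\xi$ the lattice $\gz^4$ has covolume one. Let $\mu_1\le\dots\le\mu_4$ be its successive minima, and $\mu_1^*$ its first minimum in the dual norm. We use three standard facts \cite{Cas,Henk}: $\mu_1\mu_2\mu_3\mu_4\asymp1$; $\mu_4\mu_1^*\asymp1$; and a centred ball of bounded radius contains $\ll\prod_i(1+1/\mu_i)$ lattice points.

\begin{lemma}\label{L5}
On a fixed compact subset of $\Si$, the set where $\min(\mu_1,\mu_1^*)\le\ve$ has area $\ll K\ve^2$.
\end{lemma}

\begin{proof}
Since $K\ge1$ we may assume that $\ve$ is small. Suppose that $|v|_\xi\le\ve$ for a non-zero $v\in\gz^4$ with $v\cdot\xi\ge0$, and put $h=|v|$. Then
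\[
1\le h\le\ve H\ ,\qquad|\hat v-\xi|\ll\ve/h\ ,\qquad|\hat v\cdot n_\xi|\le\ve/(hH)\ .
\]
By (\ref{taylor}), $\Phi(\hat v)\ll h^{-2}$. According to (\ref{enlarge}) there are thus $\ll Kh^2$ possible vectors $v$ in a dyadic range of lengths about $h$.

Fix $v$ and one admissible point $\xi_0$. Use the projection to $T_{\xi_0}$ as a chart, with the first axis along a principal axis of $Q_{\xi_0}$ on $T_{\xi_0}$. Differentiating $\xi\cdot n_\xi=0$ and using $\partial_1\xi\cdot n_\xi=0$, one finds $\xi\cdot\partial_1n_\xi=0$. A second differentiation gives
\[
\xi\cdot\partial_1^2n_\xi=-\partial_1\xi\cdot\partial_1n_\xi=-Q_\xi(\partial_1\xi,\partial_1\xi)/|\nabla\Phi(\xi)|\ .
\]
Hence $|\partial_1^2(\hat v\cdot n_\xi)|\gg1$ on a square of side $O(\ve/h)$ that contains all admissible $\xi$. Each line parallel to the first axis therefore meets the admissible set in length $\ll(\ve/hH)^{1/2}$. Summing over dyadic $h\le\ve H$, the total area is
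\[
\ll\sum_hKh^2\,\frac{\ve}{h}\,\Big(\frac{\ve}{hH}\Big)^{1/2}\ll K\ve^2\ .
\]

To treat $\mu_1^*$, let $\xi^*$ be the unit vector along $(\xi_1^{\nu-1},\dots,\xi_4^{\nu-1})$. Since $(\nu-1)\nu^*=\nu$ and $(\nu-1)(\nu^*-1)=1$, the map $\xi\mapsto\xi^*$ is a diffeomorphism of $\Si$ onto the surface belonging to $\nu^*$. With $I={\rm diag}(1,1,-1,-1)$ one has $\xi^*=\pm In_\xi$, and the normal at $\xi^*$ is $\pm I\xi$. The norm dual to $|\cdot|_\xi$ is therefore $v\mapsto|Iv|_{\xi^*}$, and the first part of the proof applies with $\nu^*$.
\end{proof}

Put $M:=1/\mu_1+1/\mu_1^*$. For a set $U$ of area $|U|$ in a fixed compact part of $\Si$, Lemma \ref{L5} implies
\[
\int_UM\ll\int_0^\infty\min(|U|,K/s^2)\,ds\ll\sqrt{K|U|}\ .
\]

We now introduce a parameter $\la$, larger than a suitable constant, and assume
\begin{equation}\label{param}
H\ge\la^9\ ,\qquad Y:=\la^5\ .
\end{equation}
Implied constants never depend on $\la$. Call $\xi$ {\it degenerate} if $\mu_2\le1/Y$ and $\mu_3\ge Y$. At any other point either $1/(\mu_1\mu_2)\le Y/\mu_1$, or $1/(\mu_1\mu_2)\asymp\mu_3\mu_4\ll Y/\mu_1^*$. Moreover $\mu_1\ll1$ and $1/(\mu_1\mu_2\mu_3)\asymp1/\mu_1^*$. Thus $\prod_i(1+1/\mu_i)\ll YM$ at non-degenerate points.

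For $x\in\cS$ the set $\Omega_x:=\{\xi\in\Si;\ |\xi-\hat x|\le1/H\}$ has area $\asymp H^{-2}$, and on it $|x|_\xi\ll1$ by (\ref{norms}). We call $x$ {\it planar} if $\Omega_x$ contains a degenerate point, and {\it regular} otherwise. Integrating over $U$ the number of regular $x$ with $\xi\in\Omega_x$ yields
\begin{equation}\label{regular}
\#\{x\in\cS\mbox{ regular};\ \Omega_x\subset U\}\ll H^2Y\int_UM\ll\la^5\sqrt{K|U|}\,H^2\ .
\end{equation}

\subsection{Solutions in Rational Planes}

We first show that along a line $\Phi$ behaves like a cubic polynomial.

\begin{lemma}\label{L6}
Let $\eta\perp b$ be unit vectors. Write $\Phi(\eta+tb)=\sum_kc_kt^k$ and $c_*=\max_{k\le3}|c_k|$.
\begin{enumerate}
\item[(i)] For $r$ below a suitable constant and $|t|\le r$, the terms with $k\ge4$ sum to $O(r\max_{k\le3}|c_k|r^k)$. Moreover $\sup_{|t|\le r}|\Phi(\eta+tb)|\asymp\max_{k\le3}|c_k|r^k$.
\item[(ii)] If $\eta=\hat x$ with $x\in\cS$ non-diagonal, then $c_*\gg1/H$.
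\end{enumerate}
\end{lemma}

\begin{proof}
Put $\beta_i=b_i/\eta_i$ and $w_i=\pm\eta_i^\nu$, with the signs of $\Phi$. Then $c_k=\binom\nu km_k$ with $m_k=\sum_iw_i\beta_i^k$. Because $\nu\ne0,1,2$ we have $c_*\asymp\max_{k\le3}|m_k|$. The $m_k$ obey a linear recursion of order four with bounded coefficients, so that $c_k\ll C^kc_*$ for some constant $C$. The tail is thus $O(c_*r^4)$. Since all norms on cubic polynomials are equivalent, (i) follows.

For (ii) note that $\sum\eta_i^2\beta_i=0$ and $\sum\eta_i^2\beta_i^2=1$. Hence the $\beta_i$ split into two non-empty groups separated by a gap of at least $\frac13$. Interpolate at the $\beta_i$ a smooth step function which passes from $0$ to $1$ within this gap. By Newton's formula the resulting polynomial has degree at most three and bounded coefficients. The sum of the $w_i$ over either group is therefore $O(c_*)$. If $c_*$ is small, each group must consist of two indices $i,j$ with opposite signs, and then $|x_i-x_j|\ll Hc_*$ for both groups. One of these two differences is a non-zero integer.
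\end{proof}

The next lemma is the central step. A plane carrying many solutions of size $H$ will be seen to carry disproportionately many solutions of size $H/\la$.

\begin{lemma}\label{L7}
Under (\ref{param}) the number of non-diagonal planar solutions is $\ll\la^{-2/3}KH^2$.
\end{lemma}

\begin{proof}
{\it 1. The plane attached to a solution.} For each such $x$ choose a degenerate $\xi_x\in\Omega_x$. Let $\Pi_x$ be the plane spanned by vectors realizing $\mu_1$ and $\mu_2$ at $\xi_x$. It contains every $v\in\gz^4$ with $|v|_{\xi_x}<Y$, and in particular $x$. Let $b\in\Pi_x$ be a unit vector orthogonal to $x$. With the coefficients $c_k$ of $\Phi(\hat x+tb)$ define $r=r_x>0$ by
\[
\max_{1\le k\le3}|c_k|\,r^k=\la^2H^{-2}\ .
\]
Since $c_0\ll H^{-2}$, Lemma \ref{L6}(ii) gives $r\ll(\la^2/H)^{1/3}\le\la^{-7/3}$. Since $c_2,c_3\ll1$, we also have $\min(1,Hr)\gg(1+H|c_1|)^{-1}$.

Let $\eta\perp b'$ be unit vectors in $\Pi_x$ with $|\eta-\hat x|\le3r$. Apply Lemma \ref{L6}(i) first at $\hat x$ with $5r$, and then at $\eta$ with $r$. This gives
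\begin{equation}\label{along}
|\Phi(\eta)|+r\,|\nabla\Phi(\eta)\cdot b'|+r^2|Q_\eta(b',b')|\ll\la^2H^{-2}\ .
\end{equation}

The lattice $\Pi_x\cap\gz^4$ has a basis $v_i=s_i\hat x+t_ib$, $i=1,2$, with $|v_i|_{\xi_x}\le1/Y$. Thus $|s_i|\le H/Y$. By (\ref{norms}) with $\La=1$ and its converse, $|t_i|(1+H|c_1|)\ll1/Y$. Writing $d_x$ for the ordinary covolume of this lattice, we obtain
\begin{equation}\label{covol}
t_i\ll\min(1,Hr)/Y\ ,\qquad d_x\ll H\min(1,Hr)/Y^2\ .
\end{equation}
Give the point $s\hat x+tb$ the coordinates $(u_1,u_2)=(s/H,\,t/Hr)$. In these coordinates the lattice has a basis of length $O(1/Y)$. We denote its covolume in them by $\Delta$.

{\it 2. Solutions of size $H$.} Let $\cA_x$ be the set of $y\in\cS\cap\Pi_x$ with $|\hat y-\hat x|\le3r$. Such a point has $u_1\asymp1$ and slope $\tau=u_2/u_1\in[-4,4]$. By Lemma \ref{L6}(i) and $r\la^2\ll1$ it satisfies
\[
\la^{-2}H^2\sum_{k\le3}c_kr^k\tau^k\ll\la^{-2}\ .
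\]
The largest coefficient of this non-constant polynomial has modulus one. By Lagrange interpolation, $\tau$ is confined to at most three intervals of length $O(\la^{-2/3})$. The corresponding sectors, enlarged by $O(1/Y)$, have area $O(\la^{-2/3})$. Hence
\begin{equation}\label{Abound}
\#\cA_x\ll\la^{-2/3}/\Delta\ .
\end{equation}

{\it 3. Solutions of size $H/\la$.} The square $1/\la\le u_1\le2/\la$, $0\le u_2\le1/\la$ contains $\gg\la^{-2}/\Delta$ lattice points. Let $\cB_x$ consist of those points $z$ in it for which the greatest common divisor $g(z)$ of the four components is at most $\la$.

The excluded points are few. Two non-parallel lattice vectors of length at most $\rho$ enclose an angle of at least $\Delta/\rho^2$. Hence there are at most $2+O(\rho^2/\Delta)$ primitive vectors of that length. The shortest non-zero vector has length $\gg Y\Delta$, so only values $g\ll1/(\la Y\Delta)$ occur. Taking $\rho=3/(g\la)$ and summing over $g>\la$, we find $\ll1/(\la Y\Delta)+1/(\la^3\Delta)$ excluded points. Thus $\#\cB_x\gg\la^{-2}/\Delta$, and by (\ref{Abound})
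\begin{equation}\label{AB}
\#\cA_x\ll\la^{4/3}\,\#\cB_x\ .
\end{equation}
Every $z\in\cB_x$ has $|z|\asymp H/\la$ and makes an angle of at most $r_x$ with $x$. By (\ref{along}) it lies in $\cS_{A'}(H/\la)$, with $A'$ independent of $\la$. Hence (\ref{enlarge}) gives
\begin{equation}\label{union}
\#\bigcup_x\cB_x\ll KH^2/\la^2\ .
\end{equation}

{\it 4. Selection.} Run through the non-diagonal planar solutions in order of non-increasing $r_x$. Select $x$ unless it belongs to $\cA_y$ for some $y$ selected earlier. The sets $\cA_x$ with selected $x$ cover all solutions to be counted. In view of (\ref{AB}) and (\ref{union}), it remains to show that no $z$ lies in three of the corresponding sets $\cB_x$.

Suppose that some $z$ does. If two selected solutions $x,y$ have the same plane, then $|\hat x-\hat y|>3\max(r_x,r_y)$ and $\cB_x\cap\cB_y=\emptyset$. The three planes are therefore distinct, and any two of them intersect in $\rz z$.

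Choose $\zeta\in\Si$ with $|\zeta-\hat z|\ll\la^2H^{-2}$. For each of the three solutions $x$ let $b_x'\in\Pi_x$ be a unit vector orthogonal to $z$, and put $\delta_x=(\la/Hr_x)^2$. By (\ref{along}) the numbers $b'_x\cdot\zeta$, $b_x'\cdot n_\zeta$ and $Q_\zeta(b_x',b_x')$ are all $O(\delta_x)$. Now $Q_\zeta$ has exactly two null directions in $T_\zeta$, and they are simple zeros. So $b_x'$ lies within $O(\min(1,\delta_x))=O(\la/Hr_x)$ of one of them. Two of the three solutions, say $x$ and $y$ with $r_x\le r_y$, share a null direction. After a choice of signs,
\[
|b_x'-b_y'|\ll\la/(Hr_x)\ .
\]

Write $\hat x=\hat z\cos\vartheta+b_x'\sin\vartheta$ with $|\vartheta|\le r_x$, and put $\eta:=\hat z\cos\vartheta+b_y'\sin\vartheta\in\Pi_y$. Then $|\eta-\hat y|\le2r_y$ and $|\eta-\xi_x|\ll\la/H$. Let $b'\in\Pi_y$ be a unit vector orthogonal to $\eta$. From (\ref{along}) for $y$ and (\ref{norms}) with $\La=\la$ we obtain
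\[
|\eta|_{\xi_x}\ll\la^2/H\ ,\qquad|b'|_{\xi_x}\ll\la^2/\min(1,Hr_y)\ .
\]
By (\ref{covol}) the covolume of $\Pi_y\cap\gz^4$ in the norm $|\cdot|_{\xi_x}$ is at most $d_y|\eta|_{\xi_x}|b'|_{\xi_x}\ll\la^4/Y^2=\la^{-6}$. Minkowski's theorem provides a non-zero $w\in\Pi_y\cap\gz^4$ with $|w|_{\xi_x}\ll\la^{-3}$. This vector also lies in $\Pi_x$, so it is parallel to $z$. As $|w|\ll H\la^{-3}$, we conclude that $g(z)\ge|z|/|w|\gg\la^2$. For large $\la$ this contradicts $g(z)\le\la$.
\end{proof}

\subsection{Induction on Scales}

We can now prove Theorem \ref{T1}. Adding the diagonal, regular and planar solutions, we get from (\ref{regular}) and Lemma \ref{L7}
\[
H^{-2}\#\cS_A(H)\ll1+\la^5\sqrt{K(H)}+\la^{-2/3}K(H)\ ,\qquad H\ge\la^9\ .
\]
For $H<\la^9$ the left side is trivially $O(\la^{18})$. Use this with $A=2$, for both exponents and at all scales up to $H$. Since $K$ is non-decreasing,
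\[
K(H)\le C\big(\la^{18}+\la^5\sqrt{K(H)}+\la^{-2/3}K(H)\big)
\]
with $C$ depending only on $\nu$. Fixing $\la$ so large that $C\la^{-2/3}\le\frac12$, we see that $K(H)$ is bounded. The first assertion follows.

For the second assertion we may assume that $\kappa$ is small and that $\kappa\ge1/H$. The diagonal solutions with $0<|x_1-x_3|\le\kappa H$ number $O(\kappa H^2)$. For any solution in question, $\Omega_x$ lies in the part $U$ of a compact subset of $\Si$ on which $\xi_1-\xi_3\ll\kappa$. Where $\xi_1=\xi_3$, the vector $(1,0,-1,0)$ is orthogonal to $\xi$ and not parallel to $n_\xi$. So $\xi_1-\xi_3$ has non-vanishing gradient on $\Si$ there, and $|U|\ll\kappa$. By (\ref{regular}) and Lemma \ref{L7} the count is
\[
\ll\big(\kappa+\la^5\kappa^{1/2}+\la^{-2/3}\big)H^2\ .
\]
The choice $\la=\kappa^{-1/12}$ satisfies (\ref{param}) and completes the proof.\qed

\section{Global Eigenvalue Statistics}

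\subsection{The Normalized Fluctuations}

We return to a rational torus and regard $N$, $N_{fl}$, $\cV$ and $W$ also as functions of the unfolded variable $y=\overline N=\frac{4\pi}3VR^3$. As in \cite{Bolte}, $\ez_x$ denotes the mean over $y\in I_x=[x-\Delta x,x+\Delta x]$, where $\Delta x=cx^\alpha$ and $c>0$.

\begin{theorem}\label{T2}
Let $\rz^3/\cL$ be a rational flat torus, and define $\cV$ and $W$ by (\ref{SB}) and (\ref{Wdef}).
\begin{enumerate}
\item[(a)] For every bounded continuous $g$ and every probability density $\rho$ on $(0,\infty)$,
\[
\lim_{X\to\infty}\frac1X\int_0^\infty g(W(y))\,\rho\Big(\frac yX\Big)\,dy=\frac1{\sqrt{2\pi}}\int_{-\infty}^{+\infty}g(w)\,e^{-w^2/2}\,dw\ .
\]
\item[(b)] Let $\frac23\le\alpha<1$. As $x\to\infty$ outside a set of density zero, $\ez_x[N_{fl}^2]\sim\cV(x)$, and the distribution of $N_{fl}(y)/\sqrt{\ez_x[N_{fl}^2]}$ on $I_x$ converges weakly to the standard Gaussian.
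\end{enumerate}
\end{theorem}

For $\cL=\gz^3$ part (a) contains the statement made in the Introduction. The scale $x^{2/3}$ in (b) is the wavelength of the oscillation caused by the shortest periodic orbit. It is also the scale $L_{max}$ which, according to \cite{Bolte}, separates the universality regime from the saturation regime in three dimensions.

\begin{theorem}\label{T3}
Let $\frac13<\gamma<1$ and $\varrho:=\max(0,2-3\gamma)$. Let $y$ and $L$ be independent and uniformly distributed on $[X,2X]$ and $[X^\gamma,2X^\gamma]$. As $X\to\infty$, the pair $(W(y),W(y+L))$ converges in distribution to a centred Gaussian vector with unit variances and correlation $\varrho$. In particular,
\[
\frac{N(y+L)-N(y)-L}{\sqrt{2(1-\varrho)\,\cV(y)}}
\]
converges in distribution to the standard Gaussian.
\end{theorem}

\subsection{Fourth Moments and the Local Variance}

Let $\chi$ be a Schwartz function whose Fourier transform is supported in $[-1,1]$ and satisfies $\hat\chi(0)=1$. The local average
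\[
\cK_\La f(R):=\int\La\chi(\La u)\,f(R-u)\,du
\]
multiplies $e(\omega R)$ by $\hat\chi(\omega/\La)$. We show that the local mean square of $h_\ell$, taken over many wavelengths, is nearly constant. Put
\[
C_{\ell\ell'}:=2B_P\int_0^\infty\psi(v/\ell)\,\psi(v/\ell')\,\frac{dv}v\ .
\]

\begin{lemma}\label{L8}
Fix $P$ and $0<\ve<\frac14$. Let $T^\ve\le\ell,\ell'\le T^{1-\ve}$ with $\frac14\le\ell/\ell'\le4$, and let $\La=\kappa\ell$ with $T^{-1/12}\le\kappa\le1$. Then
\[
\|h_\ell\|_4\ll1\ ,\qquad\big\|\cK_\La(h_\ell\overline{h_{\ell'}})-C_{\ell\ell'}\big\|_2\ll\kappa^{1/36}+T^{-\ve}\ .
\]
\end{lemma}

\begin{proof}
Suppose first that $\min(\ell,\ell')\le T^{1/3}$. Put $H=\ell^2$, so that $1/T\ll H^{-3/2}$. The function $h_\ell^2$ has coefficients $O(1/H)$ and frequencies $\sqrt n+\sqrt{n'}$ with $n,n'\asymp H$. Lemma \ref{L4} and Theorem \ref{T1} with $\nu=\frac12$ give $\|h_\ell\|_4\ll1$.

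In $\cK_\La(h_\ell\overline{h_{\ell'}})$ the terms $n=n'$ sum to $C_{\ell\ell'}+O(1/H)$, because $c_P^2$ is periodic with mean $B_P$. The other terms have frequencies $\sqrt n-\sqrt{n'}$ with $0<|n-n'|\ll\kappa H$. By Lemma \ref{L4} and Theorem \ref{T1} their mean square is $\ll\kappa^{1/18}$.

Now let $\ell,\ell'>T^{1/3}$ and put $H=T/\ell$. Then $T^\ve\le H\le T^{2/3}$ and $\La\ge T^{1/4}$. We use Lemma \ref{L3} and the variable $pR^2/4$. This variable ranges over an interval of length $\asymp T^2$, and $T^{-2}\le H^{-3}$. Lemma \ref{L4} and Theorem \ref{T1} with $\nu=-1$ again give $\|h_\ell\|_4\ll1$. Moreover, on $[T/4,4T]$,
\[
h_\ell\overline{h_{\ell'}}=\frac1H\sum_{q,q'\asymp H}a_{qq'}(R)\,e(\omega_{qq'}R^2)+O(T^{-2/3})\ ,\qquad\omega_{qq'}=\frac p4\Big(\frac1q-\frac1{q'}\Big)\ ,
\]
where $|a_{qq'}|+T|a_{qq'}'|\ll1$. Since $h_\ell,h_{\ell'}\ll T$ everywhere, the range $|u|>1$ is negligible in the integral defining $\cK_\La$. For $|u|\le1$,
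\[
a_{qq'}(R-u)\,e\big(\omega_{qq'}(R-u)^2\big)=a_{qq'}(R)\,e\big(\omega_{qq'}R^2-2\omega_{qq'}Ru\big)+O\big(|u|/T+u^2/H\big)\ .
\]
After summation and integration these errors amount to $O(H/\La T+\La^{-2})$. Thus, on $[T/2,3T]$,
\[
\cK_\La(h_\ell\overline{h_{\ell'}})=\frac1H\sum_{q,q'}a_{qq'}(R)\,\hat\chi\Big(\frac{2\omega_{qq'}R}{\La}\Big)\,e(\omega_{qq'}R^2)+O(T^{-1/2})\ .
\]
As $|\hat c|^2$ is periodic with mean $B_P/p$, the terms $q=q'$ give
\[
\sum_q|\hat c(q)|^2\,\frac{2p}q\,\psi\Big(\frac{pR}{2q\ell}\Big)\psi\Big(\frac{pR}{2q\ell'}\Big)=C_{\ell\ell'}+O(1/H)\ .
\]
The other terms vanish unless $0<|q-q'|\ll\kappa H$. Their amplitudes $a_{qq'}\hat\chi$ are $O(1)$ with derivatives $O(1/T)$. Lemma \ref{L4} and Theorem \ref{T1} bound their mean square by $O(\kappa^{1/18})$.
\end{proof}

\subsection{A Central Limit Theorem for the Periodic Orbit Sum}

Orbits of very different lengths oscillate on very different scales, like the terms of a lacunary series \cite{SZ}. We exploit this with Bernstein's blocks and Lindeberg's telescoping argument. A slowly varying weight is included for later use.

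\begin{prop}
Fix $0\le s<t\le1$, $\xi\in\rz$ and $C>0$. As $T\to\infty$,
\[
\big\langle w\,e^{i\xi F_{s,t}/\si}\big\rangle=\langle w\rangle\,e^{-(t-s)\xi^2/2}+o(1)\ ,
\]
uniformly for complex Lipschitz functions $w$ supported in $[T,2T]$ with $|w|\le C$ and $\|w'\|_2\le CT^s$.
\end{prop}

\begin{proof}
Fix $P$ and a small $\ve>0$, and let $D:=[(\log\log T)^2]$. Divide the powers of two in $[T^{s+\ve},T^{t-\ve}]$ into consecutive blocks of $D^2$ elements, separated by gaps of $D$ elements, and discard an incomplete last block. Let $J\ll\log T$ be the number of blocks. Let $\ell_j$ be the least element of the $j$-th block and $f_j$ the sum of ${\rm Re}\,h_\ell$ over this block. Put $S_j=f_1+\dots+f_j$ and $S_0=0$.

The gaps and the ends comprise $O(\ve\log T)+o(\log T)$ dyadic ranges. Hence (\ref{MV}) and Lemma \ref{L1} give
\begin{equation}\label{approx}
\limsup_{T\to\infty}\ \si^{-2}\|F_{s,t}-S_J\|_2^2\ll\ve+1/P\ ,
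\end{equation}
with a constant independent of $\ve$ and $P$. In the rest of the proof constants may depend on both.

Put $Z_j:=w\,e^{i\xi S_j/\si}$ and $\La_j:=2^{-D/2}\ell_j$. All lengths in $S_{j-1}$ are at most $2^{-D}\ell_j$, and $T^s\le T^{-\ve}\ell_j$. By (\ref{MV}) therefore $\|Z_{j-1}'\|_2\ll2^{-D}\ell_j$. For any function $f\ll T^3$,
\begin{equation}\label{smooth}
\big\langle Z_{j-1}(f-\cK_{\La_j}f)\big\rangle=\int\La_j\chi(\La_ju)\,\big\langle[Z_{j-1}-Z_{j-1}(\cdot+u)]f\big\rangle\,du\ll2^{-D/2}\|f\|_2+\frac1T\ .
\end{equation}
Indeed, for $|u|\le T/2$ the inner mean is at most $|u|\,\|Z_{j-1}'\|_2\|f\|_2$, and larger $u$ are negligible.

All frequencies of $f_j$ are at least $\ell_j/2$ in modulus, so $\cK_{\La_j}f_j=0$. Similarly $\cK_{\La_j}(f_j^2)=\frac12\sum\cK_{\La_j}(h_\ell\overline{h_{\ell'}})$, where $\ell,\ell'$ run through the block and only the $O(D^2)$ pairs with $\frac14\le\ell/\ell'\le4$ contribute. Define
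\[
\si_j^2:=\frac12\sum_{\ell,\ell'}C_{\ell\ell'}=B_P\int_0^\infty\Big(\sum_\ell\psi(v/\ell)\Big)^2\frac{dv}v=B_P\big(D^2+O(1)\big)\log2\ .
\]
For large $T$ Lemma \ref{L8} applies with $T^{-1/12}\le\kappa\le2^{-D/2}$. It gives $\|f_j\|_4\ll D^2$ and $\|\cK_{\La_j}(f_j^2)-\si_j^2\|_2\ll D^22^{-D/72}$. Taking $f=f_j$ and $f=f_j^2$ in (\ref{smooth}), we find
\[
|\langle Z_{j-1}f_j\rangle|+|\langle Z_{j-1}(f_j^2-\si_j^2)\rangle|\ll D^4\,2^{-D/72}\ .
\]
This is smaller than any power of $1/\log T$. Expanding $e^{i\xi f_j/\si}$ to second order, with $\|f_j\|_3^3\ll D^6$ for the remainder, we arrive at
\[
\langle Z_j\rangle=\Big(1-\frac{\xi^2\si_j^2}{2\si^2}\Big)\langle Z_{j-1}\rangle+O\big(D^6\si^{-3}\big)\ .
\]
The factors lie in $[0,1]$ for large $T$, and $JD^6\si^{-3}\to0$. Furthermore $\max_j\si_j/\si\to0$ and $\sum_j\si_j^2\sim B_P(t-s-2\ve)\log T$. Iteration yields
\[
\langle Z_J\rangle=\langle w\rangle\exp\Big(-\frac{\xi^2}2\,(t-s-2\ve)\,\frac{B_P}B\Big)+o(1)\ .
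\]
By (\ref{approx}) the assertion follows on letting $\ve\to0$ and $P\to\infty$.
\end{proof}

\subsection{From Periodic Orbits to Eigenvalues}

Given $X$, define $T$ by $\frac{4\pi}3VT^3=X/2$. Then $y\in[X/2,4X]$ corresponds to $R\in[T,2T]$, and $dy/X=\frac32(R/T)^2\,dR/T$. This Jacobian will be absorbed into the weight $w$.

\begin{proof}[Proof of Theorem \ref{T2}(a)]
Let $\rho$ be smooth and supported in $[\frac12,4]$. By (\ref{WF}) and the Proposition with $s=0$, $t=1$, the characteristic function of $W$ tends to $e^{-\xi^2/2}$. L\'evy's continuity theorem gives the claim for such $\rho$. A partition of unity, a rescaling of $X$ and approximation in $L^1$ extend it to all $\rho$.
\end{proof}

The uniformity in $w$ allows us to pass to short intervals. Let $0\le s<1$ and $(2-s)/3\le\beta<1$. Let $J_x$ be either $[x-cx^\beta,x+cx^\beta]$ or $[x+X^\beta,x+2X^\beta]$. We claim that
\begin{equation}\label{local}
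\frac1X\int_X^{2X}\Big|\frac1{|J_x|}\int_{J_x}\big(e^{i\xi F_{s,1}/\si}-e^{-(1-s)\xi^2/2}\big)\,dy\Big|\,dx\to0\ .
\end{equation}
To prove this, write the absolute value as multiplication by a measurable phase $\phi(x)$ and exchange the integrations. This produces the weight
\[
w(y)=\int_X^{2X}\frac{\phi(x)}{|J_x|}\,{\bf 1}_{J_x}(y)\,dx\ .
\]
For large $X$, the $x$ with $y\in J_x$ form an interval of length $O(X^\beta)$, whose endpoints are Lipschitz functions of $y$ with bounded constants. Hence $w$ is bounded, is supported in $[X/2,4X]$, and has $dw/dy\ll X^{-\beta}$. Thus $dw/dR\ll T^{2-3\beta}\le T^s$, and (\ref{local}) follows from the Proposition.

\begin{proof}[Proof of Theorem \ref{T2}(b)]
Take $s=0$ and $J_x=I_x$ in (\ref{local}), and use (\ref{WF}). Then $\ez_x[g(W)]$ converges in $L^1([X,2X],dx/X)$ to the Gaussian mean of $g$ when $g(w)=e^{i\xi w}$. By Fourier inversion and dominated convergence the same holds for all smooth $g$ of compact support.

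By (\ref{WF}) and Fubini's theorem, the mean of $\ez_x[W^2]$ over $[X,2X]$ is at most $1+o(1)$. On the other hand $\ez_x[W^2]\ge\ez_x[g(W)]$ whenever $g(w)\le w^2$, and the Gaussian mean of such a test function can be arbitrarily close to one. Hence $\ez_x[W^2]\to1$ in $L^1$ as well.

Now choose a countable set of test functions which is dense in $C_0(\rz)$. A diagonal argument provides one set of density zero outside of which all these limits hold pointwise. Since $\cV(y)\sim\cV(x)$ uniformly on $I_x$, the claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Put $U_1=-F_{0,\varrho}/\si$ and $U_2=-F_{\varrho,1}/\si$, so that $W-U_1-U_2\to0$ in mean square. If $\varrho=0$, then $U_1=0$. Otherwise the shift by $L$ changes $R$ by $O(T^{-\varrho})$, while $\|F_{0,\varrho}'\|_2\ll T^\varrho$ by (\ref{MV}). In both cases $U_1(y+L)-U_1(y)\to0$ in mean square.

We average first over $L$, using (\ref{local}) with $s=\varrho$ and $\beta=\gamma$. The joint characteristic function becomes
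\[
e^{-(1-\varrho)\xi_2^2/2}\ \frac1X\int_X^{2X}e^{i(\xi_1+\xi_2)U_1}\,e^{i\xi_1U_2}\,dy+o(1)\ .
\]
Approximate the uniform density in $L^1$ by a smooth one. Its product with $e^{i(\xi_1+\xi_2)U_1}$ is an admissible weight in the Proposition for $(s,t)=(\varrho,1)$. If $\varrho>0$, apply the Proposition once more with $(s,t)=(0,\varrho)$. The limit is
\[
\exp\Big(-\tfrac12\big[(1-\varrho)(\xi_1^2+\xi_2^2)+\varrho\,(\xi_1+\xi_2)^2\big]\Big)\ ,
\]
as asserted. The last statement follows because $\cV(y+L)\sim\cV(y)$.
\end{proof}

\subsection{Summary of the Global Statistics}\label{summary}

We finally compare the results with the conjecture of \cite[section 3.4]{Bolte}, and add two consequences.

\begin{enumerate}
\item {\it Rational tori.} Every rational flat torus in three dimensions is classically integrable and has only families of periodic orbits. Nevertheless its normalized fluctuations have a standard Gaussian limit distribution. Both the non-Gaussian law and the faster than Gaussian decay conjectured for integrable systems fail for these tori. A Gaussian limit for $W$ therefore does not characterize chaos, even among geodesic flows.

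\item {\it Billiards.} Consider a box with sides $a_1,a_2,a_3$ such that all $a_i^2/a_j^2$ are rational, with Dirichlet or Neumann conditions. Rescale it so that the lattice $\cL=\bigoplus_i2a_i\gz$ is normalized as above. Eight times the staircase of the box equals that of $\rz^3/\cL$, minus or plus the lattice point counts in the three coordinate planes, up to $O(R)$. The latter counts equal their area terms up to $O(R)$. After subtraction of the volume and surface terms, the staircase of the box is thus $\frac18N_{fl}+O(R)$. Since $R=o(\sqrt\cV)$, Theorem \ref{T2}(a) holds for it with $\cV/64$ in place of $\cV$. This includes the cube.

\item {\it Topologically generic tori.} Fix $c$ and $\frac23\le\alpha<1$. For fixed large $x$, the function $N_{fl}\in L^2(I_x)$ is non-zero and depends continuously on the Gram matrix of the lattice. Consider the tori for which, at some $x>k$, the distribution of $N_{fl}/\sqrt{\ez_x[N_{fl}^2]}$ has L\'evy distance less than $1/k$ from the standard Gaussian. They form an open set, which is dense by Theorem \ref{T2}(b). Intersecting over $k$ gives a dense $G_\delta$ set of flat three dimensional tori for which the Gaussian is a limit point. For none of them can a non-Gaussian limit exist.

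\item {\it The transition scale.} On average over $L\asymp x^\gamma$, the number of levels in an interval of length $L$ is asymptotically Gaussian for all $\frac13<\gamma<1$, that is, on both sides of $L_{max}\asymp x^{2/3}$. The fluctuations at the two endpoints become independent exactly when $\gamma\ge\frac23$. In this averaged sense the critical exponent $1-\frac1d$ proposed in \cite{Bolte} is confirmed for these tori.
\end{enumerate}

The rational tori form a set of Lebesgue measure zero. Our results hence do not contradict a version of the conjecture that is restricted to almost all integrable systems in a family. They also leave open Theorem \ref{T3} without the average over $L$, as well as the Gaussian law for classically chaotic systems.

\end{document}
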